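\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\eo}{\mathrm{EO}}
\newcommand{\so}{\widetilde{O}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\xopt}{x^{\star}}
\newcommand{\Fopt}{F^{\star}}
\newcommand{\Sopt}{S^{\star}}
\newcommand{\kick}{\textup{\textsf{Kick}}}
\newcommand{\pair}{\textup{\textsf{Pair}}}

\title{Approximate Submodular Function Minimization\\ with $\so(n/\eps)$ Evaluation Queries}
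\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In approximate submodular minimization, one is given an evaluation oracle for a submodular function on $n$ elements with real values in $[-1,1]$, and must find a set whose value is within $\eps$ of the minimum. Hamoudi, Rebentrost, Rosmanis and Santha solved this problem with $\so(n^{3/2}/\eps^2)$ classical or $\so(n^{5/4}/\eps^{5/2})$ quantum queries. Axelrod, Liu and Sidford lowered the classical bound to $\so(n/\eps^2)$, which is the number of steps of the stochastic subgradient descent behind all these algorithms.

We give a classical randomized algorithm that makes $O(\frac n\eps\log^4\frac n\eps)$ queries, with an overhead of $O(n)$ operations per query. In particular, $\Omega(n/\eps^2)$ is not a query lower bound, which answers a question of Hamoudi et al. The algorithm simulates $n$ particles that exchange momentum in random pairs. Each exchange costs $O(\log n)$ queries. The exchanges preserve a Gibbs measure exactly, so that the sampling noise does not accumulate, and submodularity bounds the total friction that they create.
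\end{abstract}

\section{Introduction}

\subsection{Submodular Minimization}

A function $F:2^V\to\R$ on a set $V$ of size $n$ is submodular if the marginal value $F(S\cup\{i\})-F(S)$ of an element $i\notin S$ can only decrease when $S$ grows. Cut functions, matroid rank functions and entropies are standard examples. Gr\"otschel, Lov\'asz and Schrijver \cite{GLS81} showed that such a function can be minimized in polynomial time from an evaluation oracle. How many evaluations are needed is still unknown.

For exact minimization, cutting plane methods use $\so(n^2)$ queries, in weakly polynomial time by Lee, Sidford and Wong \cite{LSW15} and in strongly polynomial time by Ene and Nguyen \cite{EN26}. We study the approximate problem, where $F$ has range $[-1,1]$ and the goal is a set $\bar S$ with $F(\bar S)\le\min_SF(S)+\eps$. Chakrabarty, Lee, Sidford and Wong \cite{CLSW17} solved it with $\so(n^{5/3}/\eps^2)$ queries. Hamoudi, Rebentrost, Rosmanis and Santha \cite{HRRS19} obtained $\so(n^{3/2}/\eps^2)$ classical and $\so(n^{5/4}/\eps^{5/2})$ quantum queries, and Axelrod, Liu and Sidford \cite{ALS20} obtained $\so(n/\eps^2)$ classical queries. The linear dependence on $n$ is necessary \cite{CLSW17}. It was asked in \cite{HRRS19} whether $\Omega(n/\eps^2)$ is a lower bound. A rate of $\so(n/\eps)$ is known for the related problem of approximate matroid intersection with rank queries \cite{CLSSW19,HK26}, by methods specific to matroids.

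\subsection{Hamiltonian Dynamics in Optimization and Sampling}

A particle moving without friction in a convex potential is a well-studied source of accelerated optimization methods \cite{MPT18,DJ21}. Wang et al.\ \cite{WSF26} showed that averaging such a trajectory over a long enough time reduces the optimality gap by a constant factor. Our Theorem~\ref{Thm:phase} is a statement of the same type for a random process. Discretizing these dynamics normally requires a smooth potential and accurate gradients, and neither is available at low cost in our setting.

In sampling, there are processes that avoid discretization. They move deterministically, change their velocity at random times, and preserve the target distribution exactly. The Zig-Zag process does so with stochastic gradients \cite{BFR19}, and Monmarch\'e, Rousset and Zitt \cite{MRZ20} gave processes of this kind with small jumps that approach Hamiltonian dynamics. Random interactions between pairs of particles that conserve momentum are used as thermostats in fluid simulation \cite{HK92,Low99}. We borrow these ideas. We use invariance only to bound the energy, and we never need the process to mix.

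\subsection{Previous Work}

The earlier approximate algorithms minimize the Lov\'asz extension $f$ of $F$, which is a convex function on $[0,1]^n$.

\paragraph{Sampling subgradient differences in \cite{CLSW17}.}
Stochastic subgradient descent on $f$ takes $O(n/\eps^2)$ steps, and a full subgradient costs $n$ queries. It was observed in \cite{CLSW17} that if some coordinates of a point are increased, then the subgradient decreases on all the other coordinates. A coordinate of the difference can therefore be sampled by binary search. We use this observation in Lemmas~\ref{Lem:exchange} and~\ref{Lem:pair}.

\paragraph{Anchors in \cite{HRRS19} and \cite{ALS20}.}
The classical algorithm of \cite{HRRS19} computes one exact subgradient every $\sqrt n$ steps, and estimates only the difference between the current subgradient and this anchor. In \cite{ALS20}, a binary hierarchy of anchors brings the cost of a step down to $\so(1)$ queries. Further progress thus requires fewer steps. We also use an exact anchor, but we change it only $O(\log(2/\eps))$ times.

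\subsection{Our Contributions}

Our main result reduces the dependence on $1/\eps$ from quadratic to linear, for arbitrary real-valued functions. Below, $\eo$ is the time of one query.

\medskip
\noindent{\bf Statement of Theorem \ref{Thm:main}.} {\itshape There is a classical algorithm that, given a submodular function $F:2^V\to[-1,1]$ and $0<\eps\le1$, outputs a set $\bar S$ with $\E[F(\bar S)]\le\min_SF(S)+\eps$. In expectation, it makes $O(\frac n\eps\log^4\frac n\eps)$ queries and runs in time $O(\frac n\eps\log^4\frac n\eps\cdot(\eo+n))$.}
\medskip

If a query is written as an $n$-bit vector, the running time is $\so(n/\eps\cdot\eo)$. In the linked list model of \cite{CLSW17,HRRS19}, where $\eo$ can be much smaller than $n$, the query bound is the same, but the running time improves on \cite{ALS20} only when $\eo$ exceeds $\eps n$ by polylogarithmic factors.

The algorithm gives each element $i$ a position $x_i\in[0,1]$ and a momentum $p_i$. Ideally, these particles would move under the force $-\beta\nabla f(x)$ with $\beta=\so(n/\eps)$. Running this motion for a constant time reduces the error by a constant factor. We replace the force with $\so(\beta)$ random kicks. This rests on three ingredients.

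\paragraph{Kicks that do not heat the system.}
Unbiased random kicks normally add energy at every step. We construct kicks that move momentum between two particles, have an exactly prescribed mean, and leave the Gibbs measure invariant (Proposition~\ref{Prop:kick}). The expected energy then never exceeds its initial value by more than an entropy term $\so(n)$, whatever the number of kicks. This amounts to an error of $\so(n/\beta)$ in $f$. The price is that the mean of the kicks contains a friction term in addition to the force.

\paragraph{Friction that telescopes.}
Friction could cancel the benefit of momentum. We write the difference between $\nabla f(x)$ and the anchor as a sum of exchanges between pairs, in such a way that the friction is the time derivative of an explicit vector field $G(x)$ (Proposition~\ref{Prop:rates}). Its total effect in the direction of a minimizer $\Sopt$ depends only on the two ends of the trajectory. Submodularity bounds this effect in terms of the slack of the anchor at $\Sopt$. The slack decreases geometrically from one anchor to the next, together with the error.

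\paragraph{Exact simulation.}
After smoothing $f$ with logistic noise, a pair can be drawn at exactly the required rate by choosing a random level set and running two binary searches. To choose the level efficiently we need upper bounds on the rates. We obtain them from approximate submodular \emph{maximization} (Lemma~\ref{Lem:envelope}).

\subsection{Organization of the Paper}

Section~\ref{Sec:kick} constructs the kicks and does not involve submodular functions. Section~\ref{Sec:frame} defines the particle system and proves that it reduces the error. Section~\ref{Sec:algo} simulates the system with few queries and proves the main theorem.

\subsection{Open Questions}

We do not prove that $n/\eps$ is optimal. We know of no lower bound that exceeds $n$ by a polynomial factor for any $\eps$, so $\so(n)$ queries might suffice. A second question is whether the overhead of $O(n)$ operations per query can be made polylogarithmic in the linked list model. The main obstacle is that each kick uses a fresh random set.

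\section{Preliminaries}

\paragraph{Notations.}
We take $V=[n]=\{1,\dots,n\}$ with $n\ge2$, and $[0]=\varnothing$. The standard basis of $\R^n$ is $e_1,\dots,e_n$, and $e_{ij}=e_i-e_j$. Sums over $i,j$ range over ordered pairs of distinct elements. For $u\in\R^n$ we write $u(S)=\sum_{i\in S}u_i$ and $S_\theta(u)=\{i:u_i>\theta\}$. We abbreviate $S\cup\{i\}$ and $S\setminus\{i\}$ as $S+i$ and $S-i$, and we let $F(i\mid S)=F(S+i)-F(S)$. The notation $\so(\cdot)$ hides polylogarithmic factors in $n$ and $1/\eps$.

\paragraph{Lov\'asz extension.}
We assume $F(\varnothing)=0$, after replacing $F$ with $(F-F(\varnothing))/2$ and $\eps$ with $\eps/2$ if needed. We fix a minimizer $\Sopt$, with value $\Fopt$ and indicator vector $\xopt$.

\begin{definition}
The \emph{prefixes} of a permutation $P=(P_1,\dots,P_n)$ are the sets $P[k]=\{P_1,\dots,P_k\}$ for $0\le k\le n$. Its \emph{greedy vector} $g^P$ is given by $g^P_{P_k}=F(P_k\mid P[k-1])$. We say that $P$ is \emph{consistent} with $x\in\R^n$ if $x_{P_1}\ge\dots\ge x_{P_n}$, with ties in any order. The \emph{Lov\'asz extension} is $f(x)=\inp{g^P}{x}$ for any such $P$.
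\end{definition}

\begin{proposition}[\cite{Lov83,Bac13,JB11}]\label{Prop:lv}
Let $F$ be submodular with $F(\varnothing)=0$.
\begin{enumerate}
\item \emph{\textbf{(Greedy vectors)}} $g^P(S)\le F(S)$ for all $P$ and $S$, with equality if $S$ is a prefix of $P$.
\item \emph{\textbf{(Convexity)}} $f$ is convex on $\R^n$. If $w$ has distinct coordinates and $P$ is consistent with $w$, then $\nabla f(w)=g^P$.
\item \emph{\textbf{(Level sets)}} $f(x)=\int_0^1F(S_\theta(x))\dd\theta$ for $x\in[0,1]^n$. If $F(V)=0$, then $f(w)=\int_\R F(S_\theta(w))\dd\theta$ for all $w\in\R^n$.
\item \emph{\textbf{(Boundedness)}} If $F$ has range $[-1,1]$, then $\norm{g^P}_1\le3$ for all $P$. Hence $f$ is $3$-Lipschitz for the $\ell_\infty$-norm.
\end{enumerate}
\end{proposition}

By the third property, $f\ge\Fopt$ on $[0,1]^n$, and any $x\in[0,1]^n$ can be rounded with $n$ queries to a set of value at most $f(x)$. We also need one result on maximization.

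\begin{lemma}[\cite{BFNS15}]\label{Lem:max}
There is a deterministic algorithm that, given a non-negative submodular function on $m$ elements, finds a set whose value is at least a third of the maximum, using $O(m+1)$ queries and other steps.
\end{lemma}

\paragraph{Logistic noise.}
Throughout, $Z\in\R^n$ has independent coordinates with $\Pr[Z_i>z]=1/(1+e^z)$. We have $\E Z=0$ and, for $R\ge0$,
\begin{equation}\label{Eq:tail}
\Pr[\norm Z_\infty>R]\le2ne^{-R},\qquad \E(\norm Z_\infty-R)_+\le2ne^{-R},\qquad \E\norm Z_\infty\le\ln(2n)+1 .
\end{equation}
If $q=\Pr[x_i+\sigma Z_i>\theta]$, then the density of $x_i+\sigma Z_i$ at $\theta$ is $q(1-q)/\sigma$.

\paragraph{Model of Computation.}
A query returns $F(S)$ for a given set $S$ and takes time $\eo$. For running times, we count as one operation each exact arithmetic operation, comparison, floor or elementary function on real numbers, and each uniform sample from $[0,1]$.

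\section{Random Kicks with a Prescribed Mean}\label{Sec:kick}

A momentum vector $p\in\R^n$ has \emph{kinetic energy} $K(p)=\sum_i\ln\cosh p_i$ and \emph{velocity} $v=\nabla K(p)$, that is $v_i=\tanh p_i$. All speeds are at most $1$, and $\norm p_1-n\le K(p)\le\norm p_1$.

A kick on the pair $(i,j)$ replaces $p$ with $p+se_{ij}$ for a small $s$. We look for a rate $r(p,s)$ that imitates the constant force $-ae_{ij}$ in two respects: its mean, and its effect on the density $e^{-K}$. The next result achieves both, up to terms of order $h$. The exact form of these terms is what we will need.

\begin{proposition}\label{Prop:kick}
Let $i\ne j$, $0\le a\le9/8$ and $0<h\le1/100$. There is a function $r(p,s)$ on $\R^n\times[-h,h]$, computable with $O(1)$ operations, such that for all $p$,
\begin{enumerate}
\item \emph{\textbf{(Rate)}} $0\le r(p,s)\le6/h^2$ for all $s$.
\item \emph{\textbf{(Mean)}} $\int_{-h}^hs\,r(p,s)\dd s=-(a+2hv_i)$.
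\item \emph{\textbf{(Balance)}} With $W=e^{-K}$,
\[
\int_{-h}^h\Big(W(p+se_{ij})\,r(p+se_{ij},-s)-W(p)\,r(p,s)\Big)\dd s=-\big(a(v_i-v_j)+2h(v_i^2-v_j^2)\big)W(p).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For a smooth function $\phi$ on $\R^n$, let $\phi'$ be its derivative in the direction $e_{ij}$, and let $\phi_s=\phi(p+se_{ij})$. Define the function $Y=(a+h(v_i+v_j))W$. Since $\tanh'=1-\tanh^2$,
\begin{gather*}
W'=-(v_i-v_j)W,\qquad W''=\big((v_i-v_j)^2+v_i^2+v_j^2-2\big)W,\\
Y'=-\big(a(v_i-v_j)+2h(v_i^2-v_j^2)\big)W .
\end{gather*}
Let $\chi(s)=\frac3{4h^3}(h^2-s^2)$. This function is even, vanishes at $\pm h$, and has integral $1$. All integrals in this proof are over $[-h,h]$. Set
\[
J_\phi(p,s)=\chi(s)(\phi'_s-\phi'_0)+\chi'(s)(\phi_s+\phi_0)=\frac{\mathrm d}{\mathrm ds}\big(\chi(s)\phi_s\big)-\chi(s)\phi'_0+\chi'(s)\phi_0 .
\]
The second expression and integration by parts give
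\begin{equation}\label{Eq:J}
\int J_\phi\dd s=-\phi'_0,\qquad \int sJ_\phi\dd s=-\int\chi(s)\phi_s\dd s-\phi_0 .
\end{equation}
We define $r$ by
\begin{equation}\label{Eq:r}
W(p)\,r(p,s)=\frac12J_Y(p,s)+\frac{\chi(s)}{2s}(Y_s-Y_0)-\frac hsJ_W(p,s),
\end{equation}
extended by continuity at $s=0$. It depends only on $p_i$, $p_j$ and $s$.

\emph{(Mean)} By \eqref{Eq:J},
\[
W_0\int s\,r\dd s=\frac12\Big(-\int\chi Y_s\dd s-Y_0\Big)+\frac12\Big(\int\chi Y_s\dd s-Y_0\Big)+hW_0'=-Y_0+hW'_0,
\]
which equals $-(a+2hv_i)W_0$.

\emph{(Balance)} The substitution $(p,s)\mapsto(p+se_{ij},-s)$ changes the sign of $J_\phi$. It thus changes the sign of the first term of \eqref{Eq:r} and preserves the other two. The integral in the statement is therefore $-\int J_Y\dd s=Y'_0$.

\emph{(Rate)} We have $|W'|\le2W$, so $0.98\,W_0\le W_s\le1.03\,W_0$ for $|s|\le h$. Hence $|Y_s|\le1.2\,W_0$, $|Y'_s|\le2.4\,W_0$ and $|W''_s|\le4.2\,W_0$. Since $0\le\chi\le\frac3{4h}$ and $|\chi'|\le\frac3{2h^2}$, the first two terms of \eqref{Eq:r} have total absolute value at most $(1.8/h^2+2.7/h)W_0\le2W_0/h^2$. The last term, with its sign, is
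\[
\frac3{2h^2}(W_s+W_0)-h\chi(s)\frac{W'_s-W'_0}s ,
\]
which lies between $2.9\,W_0/h^2$ and $3.1\,W_0/h^2$.
\end{proof}

\section{Framework for Approximate Submodular Minimization}\label{Sec:frame}

The algorithm works in phases. Each phase receives an anchor and returns a better one, in the following sense.

\begin{definition}
An \emph{anchor} is a pair $(y,P)$, where $y\in[0,1]^n$ and $P$ is consistent with $y$. Its \emph{gap} is $\alpha=f(y)-\Fopt$, its \emph{slack} is $\delta=\Fopt-g^P(\Sopt)$, and its \emph{error} is
\begin{equation}\label{Eq:Phi}
\Phi(y,P)=2\alpha+\delta=f(y)-\Fopt+\inp{g^P}{y-\xopt}.
\end{equation}
\end{definition}

By Proposition~\ref{Prop:lv}, $0\le\alpha\le2$ and $0\le\delta\le3$, so $0\le\Phi\le7$. These quantities appear only in the analysis.

We now fix an anchor $(y,P)$, and we rename the elements so that $P=(1,\dots,n)$. We also fix an accuracy $0<\rho\le1/30$ and the parameters
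\[
R=20\ln(n/\rho),\qquad \sigma=\rho/R,\qquad \beta=n/\sigma,\qquad h=1/(96R).
\]
Note that $R\ge68$, and that $\sigma\E\norm Z_\infty\le\rho$ by \eqref{Eq:tail}.

Let $b=g^P$ and $D(S)=F(S)-b(S)$. The function $D$ is submodular and non-negative. It vanishes on all the sets $[k]$, its greedy vectors have $\ell_1$-norm at most $6$, and $D(\Sopt)=\delta$. Its Lov\'asz extension is
\[
d(x)=f(x)-\inp bx=\int_\R D(S_\theta(x))\dd\theta\ge0,
\]
and $d(y)=0$. The smoothed functions $f_\sigma(x)=\E f(x+\sigma Z)$ and $d_\sigma(x)=\E\, d(x+\sigma Z)$ are convex and continuously differentiable. By Jensen's inequality and the Lipschitz bounds,
\begin{equation}\label{Eq:smooth}
f\le f_\sigma\le f+3\rho,\qquad d\le d_\sigma\le d+6\rho .
\end{equation}

\subsection{Exchange Rates}

For $S\subseteq V$, consider the permutation that lists $S$ in increasing order and then $V\setminus S$ in increasing order. Let $u^S$ be its greedy vector for $D$, that is
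\[
u^S_j=\begin{cases}D(j\mid S\cap[j-1])&\text{if }j\in S,\\ D(j\mid S\cup[j-1])&\text{if }j\notin S.\end{cases}
\]
For $i\notin S$ and $j\ne i$, let $c_{ij}(S)=u_j^S-u_j^{S+i}$ be the amount that $j$ loses when $i$ joins $S$. Let $c_i(S)=\sum_{j\ne i}c_{ij}(S)$.

\begin{lemma}\label{Lem:exchange}
For all $S\subseteq V$ and $i\notin S$,
\begin{enumerate}
\item $u^S$ is non-negative on $S$ and non-positive outside $S$. Moreover, $\norm{u^S}_1=2D(S)$, $u^S(\Sopt)\le\delta$ and $u^\varnothing=u^V=0$.
\item $c_{ij}(S)\ge0$. It can be non-zero only if $j<i$ and $j\notin S$, or if $j>i$ and $j\in S$.
\item $u^{S+i}-u^S=\sum_{j\neq i}c_{ij}(S)e_{ij}$, and $c_i(S)=|u_i^{S+i}|+|u_i^S|\le4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The signs follow from submodularity, since $D(j\mid[j-1])=0$. Proposition~\ref{Prop:lv} gives $u^S(S)=D(S)$, $u^S(V)=0$ and $u^S(\Sopt)\le D(\Sopt)$, which proves the first item. Adding $i$ to $S$ can only enlarge the set in the definition of $u_j^S$, and it does so only in the two listed cases. This proves the second item. The coordinates of $u^{S+i}-u^S$ sum to zero, so its $i$-th coordinate is $c_i(S)$. This coordinate also equals $F(i\mid S\cap[i-1])-F(i\mid S\cup[i-1])\le4$.
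\end{proof}

\begin{definition}
For $w\in\R^n$, let $c_{ij}(w)=c_{ij}(S_{w_i}(w))$ and $\Gamma(w)=\int_\R u^{S_\theta(w)}\dd\theta$. The \emph{exchange rates} and the \emph{friction field} at $x$ are
\[
C_{ij}(x)=\E\,c_{ij}(x+\sigma Z),\qquad G(x)=\E\,\Gamma(x+\sigma Z).
\]
\end{definition}

We first express the rates in a form that can be sampled. Given $x$ and $\theta$, let $q_i=\Pr[x_i+\sigma Z_i>\theta]$. For a set $S$, let $\gamma_i=1-q_i$ if $i\in S$, and $\gamma_i=q_i$ otherwise. With the convention $0/0=0$, define
\begin{equation}\label{Eq:lambda}
\lambda_{ij}(x,\theta,S)=|u_i^S|\cdot\gamma_i\cdot\frac{c_{ij}(S-i)}{c_i(S-i)} .
\end{equation}

\begin{lemma}\label{Lem:lambda}
We have $\sigma C_{ij}(x)=\int_\R\E\,\lambda_{ij}(x,\theta,S_\theta(x+\sigma Z))\dd\theta$. In particular, $\sigma\sum_{i,j}C_{ij}(x)\le2d_\sigma(x)$.
\end{lemma}

\begin{proof}
Let $S=S_\theta(x+\sigma Z)$. The event $i\in S$ has probability $q_i$ and is independent of $S-i$. Conditioned on $S-i=A$, the expectation of $\lambda_{ij}$ is
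\[
q_i(1-q_i)\big(|u_i^{A+i}|+|u_i^A|\big)\frac{c_{ij}(A)}{c_i(A)}=q_i(1-q_i)c_{ij}(A).
\]
On the other hand, conditioning on the value $\theta$ of $x_i+\sigma Z_i$ gives $C_{ij}(x)=\int_\R\frac{q_i(1-q_i)}\sigma\,\E\,c_{ij}(S-i)\dd\theta$. This proves the identity. The inequality follows from $\sum_{i,j}\lambda_{ij}\le\norm{u^S}_1=2D(S)$.
\end{proof}

The next proposition shows that the same rates describe both the gradient of $d_\sigma$ and the derivatives of $G$.

\begin{proposition}\label{Prop:rates}
The map $G$ is continuously differentiable, and for all $x\in[0,1]^n$,
\begin{enumerate}
\item \emph{\textbf{(Circulation)}} $\sum_{i,j}C_{ij}(x)e_{ij}=0$.
\item \emph{\textbf{(Force)}} $\sum_{i>j}C_{ij}(x)e_{ij}=\nabla d_\sigma(x)$.
\item \emph{\textbf{(Friction)}} $\sum_{j\ne i}C_{ij}(x)e_{ij}=\partial G(x)/\partial x_i$ for each $i$.
\item \emph{\textbf{(Length)}} $\sum_{i,j}C_{ij}(x)|x_i-x_j|\le6R\,d_\sigma(x)+\rho$.
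\item \emph{\textbf{(Size)}} $-2d_\sigma(x)\le\inp{G(x)}{\xopt}\le2\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w=x+\sigma Z$, which has distinct coordinates almost surely. We prove each statement for $w$ and then take expectations. Let $T_k$ be the set of the $k$ elements with the largest coordinates in $w$. If $T_{k+1}=T_k+i$, then $c_{ij}(w)=c_{ij}(T_k)$.

\emph{(Circulation)} By Lemma~\ref{Lem:exchange}, $\sum_{i,j}c_{ij}(w)e_{ij}=\sum_{k=0}^{n-1}(u^{T_{k+1}}-u^{T_k})=u^V-u^\varnothing=0$.

\emph{(Force)} Let $z^k$ be the greedy vector of $D$ for the permutation that lists $T_k$ by decreasing value of $w$, and then the other elements in increasing order. Thus $z^0=0$, $z^n=\nabla d(w)$, and $z^k$ agrees with $u^{T_k}$ outside $T_k$. Let $T_{k+1}=T_k+i$. The vector $z^{k+1}-z^k$ vanishes on $T_k$, equals $-c_{ij}(w)$ at each $j\notin T_{k+1}$, and has sum zero. By the second item of Lemma~\ref{Lem:exchange}, it equals $\sum_{j:\,j<i}c_{ij}(w)e_{ij}$. Summing over $k$ gives $\sum_{i>j}c_{ij}(w)e_{ij}=\nabla d(w)$.

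\emph{(Friction)} The map $\Gamma$ is Lipschitz. Increasing $w_i$ by a small $t$ changes $S_\theta(w)$ only for $\theta\in[w_i,w_i+t)$, from $A=S_{w_i}(w)$ to $A+i$. Hence $\partial\Gamma(w)/\partial w_i=u^{A+i}-u^A=\sum_{j\ne i}c_{ij}(w)e_{ij}$. The expectation of this bounded function of $w$ is continuous in $x$, because $Z$ has a density.

\emph{(Length)} Suppose $c_{ij}(w)>0$. By Lemma~\ref{Lem:exchange}, $w_i>w_j$ if $i>j$, and $w_i<w_j$ if $i<j$. By the first two identities, the sum of $c_{ij}(w)(w_i-w_j)$ over $i>j$ is $\inp{\nabla d(w)}w=d(w)$, and the sum over $i<j$ is $-d(w)$. Therefore $\sum_{i,j}c_{ij}(w)|w_i-w_j|=2d(w)$. Moreover,
\[
|x_i-x_j|\le|w_i-w_j|+2\rho+2\sigma(\norm Z_\infty-R)_+ \qquad\text{and}\qquad \sum_{i,j}c_{ij}(w)\le4n.
\]
Using Lemma~\ref{Lem:lambda} and \eqref{Eq:tail}, we get
\[
\sum_{i,j}C_{ij}(x)|x_i-x_j|\le2d_\sigma(x)+4R\,d_\sigma(x)+16n^2\sigma e^{-R}\le6R\,d_\sigma(x)+\rho.
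\]

\emph{(Size)} The lower bound follows from $\norm{\Gamma(w)}_1\le2d(w)$. For the upper bound, $u^{S_\theta(w)}(\Sopt)$ is at most $\delta$, and it vanishes unless $\min_iw_i\le\theta<\max_iw_i$. This interval has expected length at most $1+2\rho\le2$.
\end{proof}

\subsection{The Particle System}

A state is a pair $(x,p)\in[0,1]^n\times\R^n$. It evolves in two ways.

The \emph{free motion} is given by $\dot x=v$ and $\dot p=-\beta b$. When $x_i$ reaches $0$ or $1$ moving outwards, $p_i$ is replaced with $-p_i$. The coordinates move independently, and each conserves $\beta b_ix_i+\ln\cosh p_i$. Outside a set of states of measure zero (where a particle is at rest), each coordinate is periodic with at most two reflections per period. The state after any given time can thus be computed with $O(n)$ operations and no query. The free motion is invertible and preserves the Lebesgue measure, as a Hamiltonian flow with elastic reflections.

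For a pair $(i,j)$, let $r_{ij}$ be the function of Proposition~\ref{Prop:kick}, with $a=9/8$ if $i>j$ and $a=0$ if $i<j$. The operation $\kick(i,j)$ draws $s$ uniformly from $[-h,h]$ and, with probability $h^2r_{ij}(p,s)/6$, replaces $p$ with $p+se_{ij}$.

\begin{algorithm}[ht]
\caption{Ideal phase.}\label{Algo:ideal}
\textbf{Input:} an anchor $(y,P)$ and a real $0<\rho\le1/30$.\\
\textbf{Output:} an anchor $(y',P')$.
\begin{enumerate}
\item Draw $x(0)$ uniformly from $[0,1]^n\cap(y+[-\sigma,\sigma]^n)$, and independently $p(0)$ uniformly from $[-1,1]^n$.
\item For $t\in[0,8]$, let $(x(t),p(t))$ follow the free motion. Meanwhile, for each pair $(i,j)$, apply $\kick(i,j)$ at random times with rate $12\beta C_{ij}(x(t))/h$.
\item Draw $\tau$ uniformly from $[0,8]$ and a fresh $Z$. Let $w=x(\tau)+\sigma Z$. Output the projection $y'$ of $w$ onto $[0,1]^n$, and a permutation $P'$ consistent with $w$.
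\end{enumerate}
\end{algorithm}

The projection preserves the weak order of the coordinates, so Algorithm~\ref{Algo:ideal} does output an anchor. In step 2, the jump from $p$ to $p+se_{ij}$ due to the pair $(i,j)$ has rate density $\beta C_{ij}(x)r_{ij}(p,s)$. The total rate of the kicks is at most $\Lambda=48n\beta/h$, so the process is well defined. Its \emph{potential} is
\[
U(x)=\inp bx+\tfrac98d_\sigma(x)=f_\sigma(x)+\tfrac18d_\sigma(x).
\]
The extra term $\frac18d_\sigma$ serves two purposes. It keeps $d(x)$ small, which limits the number of kicks, and it pays for the part of the friction that does not telescope.

\begin{lemma}\label{Lem:gibbs}
Let $\pi(x,p)=e^{-\beta U(x)-K(p)}$. If the law of the initial state has density at most $L\pi$ for a constant $L$, then so does the law of the state at any time $t$.
\end{lemma}

\begin{proof}
We can describe the process as follows: it follows the free motion $\varphi_t$, and at each ring of a Poisson clock of rate $\Lambda$ it applies a Markov kernel $Q$, which may leave the state unchanged. For a density $\mu$, let $\mu Q$ be the density of its image under $Q$. By the Balance property of Proposition~\ref{Prop:kick},
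\[
\Lambda(\pi Q-\pi)=-\beta\Big(\frac98\sum_{i>j}C_{ij}(v_i-v_j)+2h\sum_{i,j}C_{ij}(v_i^2-v_j^2)\Big)\pi=-\frac98\beta\inp{\nabla d_\sigma}v\,\pi .
\]
Here the first sum is given by the Force property, and the second sum vanishes by the Circulation property. The free motion conserves $\beta\inp bx+K(p)$, also at reflections. The right-hand side is therefore the derivative of $\pi$ along the free motion. For almost every state $z$, the function $s\mapsto e^{-\Lambda s}\pi(\varphi_{-s}z)$ is thus continuous and piecewise differentiable, with derivative $-\Lambda e^{-\Lambda s}(\pi Q)(\varphi_{-s}z)$. Integrating gives
\begin{equation}\label{Eq:duhamel}
\pi=e^{-\Lambda t}\,\pi\circ\varphi_{-t}+\int_0^t\Lambda e^{-\Lambda s}\,(\pi Q)\circ\varphi_{-s}\dd s .
\end{equation}
Let $\mu$ be the initial density. Let $\mu_t^k$ be the density of the state at time $t$, restricted to the event that the clock has rung fewer than $k$ times. Then $\mu^0_t=0$. Since $\varphi$ preserves the Lebesgue measure, conditioning on the last ring gives
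\[
\mu_t^{k+1}=e^{-\Lambda t}\,\mu\circ\varphi_{-t}+\int_0^t\Lambda e^{-\Lambda s}\,(\mu^k_{t-s}Q)\circ\varphi_{-s}\dd s .
\]
The kernel $Q$ preserves inequalities between densities. By \eqref{Eq:duhamel} and induction on $k$, we get $\mu_t^k\le L\pi$ for all $k$ and $t$. We conclude by letting $k\to\infty$.
\end{proof}

This lemma takes the place of the conservation of energy.

\begin{proposition}\label{Prop:energy}
For all $t\in[0,8]$,
\[
\E\Big[f(x(t))-\Fopt+\frac18d(x(t))+\frac7{8\beta}\norm{p(t)}_1\Big]\le\alpha+5\rho .
\]
\end{proposition}

\begin{proof}
By \eqref{Eq:smooth} and $d(y)=0$, we have $U(x(0))\le f(y)+(3+\frac68)(\rho+\sigma)\le f(y)+4\rho$. Also $K(p(0))\le n$, and the initial density is at most $(2\sigma)^{-n}$. Lemma~\ref{Lem:gibbs} applies with $L=(2\sigma)^{-n}e^{\beta(f(y)+4\rho)+n}$. At time $t$ we obtain
\[
\E\,e^{\beta U(x)+K(p)-\norm p_1/8}\le L\int_{[0,1]^n\times\R^n}e^{-\norm p_1/8}\dd x\dd p=16^nL .
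\]
By Jensen's inequality and $K(p)\ge\norm p_1-n$,
\[
\E\big[\beta U(x)+\tfrac78\norm p_1\big]\le\beta(f(y)+4\rho)+n\big(2+\ln(8/\sigma)\big).
\]
The last term is at most $nR=\beta\rho$. It remains to use $U\ge f+\frac18d$.
\end{proof}

We now show that a phase reduces the error. The proof follows the quantity $\inp p{x-\xopt}$, as in the virial theorem of mechanics, with a correction for the friction.

\begin{theorem}\label{Thm:phase}
The output of Algorithm~\ref{Algo:ideal} satisfies $\E\,\Phi(y',P')\le\frac23\Phi(y,P)+14\rho$.
\end{theorem}

\begin{proof}
Let
\[
\Psi(x,p)=\frac1\beta\inp p{x-\xopt}-2h\inp{G(x)}{\xopt}.
\]
By the Friction property, the derivative of $G(x)$ along the free motion is $\dot G=\sum_{i,j}C_{ij}v_ie_{ij}$. Between reflections and kicks, $\Psi$ thus changes at rate
\[
\frac1\beta\inp pv-\inp b{x-\xopt}-2h\inp{\dot G}{\xopt}.
\]
By the Mean and Force properties, the kicks change $p$ at the expected rate $-\beta(\frac98\nabla d_\sigma+2h\dot G)$. The two contributions to $\Psi$ add up to
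\[
\Theta(x,p)=\frac1\beta\inp pv-\inp{\nabla U(x)}{x-\xopt}-2h\inp{\dot G}x ,
\]
where the terms $\inp{\dot G}{\xopt}$ have cancelled. A reflection at $x_i=0$ increases $p_i$ while $x_i-\xopt_i\le0$. A reflection at $x_i=1$ decreases $p_i$ while $x_i-\xopt_i\ge0$. Hence reflections do not increase $\Psi$. The kicks have bounded size and rate, so their compensated sum is a martingale. Writing $\Psi_t$ and $\Theta_t$ for the values at time $t$, we get
\begin{equation}\label{Eq:dynkin}
\E\Psi_8-\E\Psi_0\le\int_0^8\E\Theta_t\dd t=8\,\E\Theta_\tau .
\end{equation}

We first bound $\Theta$. By convexity and \eqref{Eq:smooth}, $\inp{\nabla d_\sigma(x)}{x-\xopt}\ge d_\sigma(x)-\delta-6\rho$. By the Length property and $|v_i|\le1$, we have $2h|\inp{\dot G}x|\le\frac18d_\sigma(x)+2h\rho$. The terms in $d_\sigma(x)$ cancel, and
\[
\Theta(x,p)\le\frac1\beta\norm p_1-\inp{\nabla f_\sigma(x)}{x-\xopt}+\frac\delta8+\rho .
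\]
Next, the Size property and $d_\sigma(x(0))\le12\rho$ give
\[
\Psi_0\le\sigma+48h\rho\le\rho,\qquad -\Psi_8\le\frac1\beta\norm{p(8)}_1+4h\delta .
\]
Let $\mathcal E=\frac87(\alpha+5\rho)$. By Proposition~\ref{Prop:energy}, $\E[f(x(t))-\Fopt+\frac1\beta\norm{p(t)}_1]\le\mathcal E$ for all $t$. Inserting these bounds into \eqref{Eq:dynkin}, the point $x=x(\tau)$ satisfies
\begin{align}
\E\big[f(x)-\Fopt+\inp{\nabla f_\sigma(x)}{x-\xopt}\big]&\le\mathcal E+\frac\delta8+\rho+\frac{\rho+\mathcal E+4h\delta}8\notag\\
&\le\frac97\alpha+\frac\delta4+8\rho\le\frac23\Phi(y,P)+8\rho .\label{Eq:contract}
\end{align}
Finally, $\E[g^{P'}\mid x]=\nabla f_\sigma(x)$ and $\norm{y'-x}_\infty\le\sigma\norm Z_\infty$. By \eqref{Eq:Phi} and Proposition~\ref{Prop:lv},
\[
\Phi(y',P')\le f(x)-\Fopt+\inp{g^{P'}}{x-\xopt}+6\sigma\norm Z_\infty .
\]
Taking expectations and using \eqref{Eq:contract} proves the theorem.
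\end{proof}

\section{Approximate Submodular Minimization with $\so(n/\eps)$ Queries}\label{Sec:algo}

It remains to generate the kicks of Algorithm~\ref{Algo:ideal} without computing the rates $C_{ij}$. Following Lemma~\ref{Lem:lambda}, we draw a level set $S$ at a rate proportional to $D(S)$, and then a pair from $S$. We keep the notation of Section~\ref{Sec:frame}. The vector $b$ is computed once per phase with $n$ queries. After that, a value of $D$ costs one query and $O(n)$ operations.

\subsection{Sampling a Pair}

\begin{lemma}\label{Lem:pair}
There is a procedure $\pair(x,\theta,S)$ that, if $D(S)>0$, outputs each pair $(i,j)$ with probability $\lambda_{ij}(x,\theta,S)/(2D(S))$, and otherwise outputs nothing. It uses $O(\log n)$ queries and $O(n\log n)$ operations.
\end{lemma}

\begin{proof}
Draw $i$ with probability $|u_i^S|/(2D(S))$. Stop without output with probability $1-\gamma_i$. Otherwise, let $A=S-i$ and draw $j$ with probability $c_{ij}(A)/c_i(A)$, noting that $c_i(A)\ge|u_i^S|>0$. By \eqref{Eq:lambda}, this is the required distribution.

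Each of the two draws is a binary search on prefix sums. For any set $T$ and index $\ell$, telescoping gives
\[
u^T(T\cap[\ell])=D(T\cap[\ell]),\qquad u^T([\ell]\setminus T)=D(T\cup[\ell])-D(T).
\]
For $T=S$, the difference of these two numbers is $\sum_{k\le\ell}|u_k^S|$. The sum of $c_{ij}(A)$ over $j\in[\ell]-i$ is $u^A([\ell])-u^{A+i}([\ell])$, plus $c_i(A)=u_i^{A+i}-u_i^A$ if $i\le\ell$. Each prefix sum thus needs $O(1)$ values of $D$.
\end{proof}

\subsection{Envelopes}

A level $\theta$ chosen uniformly would typically have $D(S)$ of order $\rho$, and rejection sampling would lose a factor $1/\rho$. We avoid this loss with an upper bound for each interval $I_k=[k\rho,(k+1)\rho)$, $k\in\mathbb Z$, that stays valid while the particles move a little.

\begin{lemma}\label{Lem:envelope}
Given $\bar x\in[0,1]^n$, one can compute with $O(n)$ queries and $O(n^2)$ operations a non-negative sequence $(M_k)_{k\in\mathbb Z}$, stored as $O(n)$ constant runs, such that
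\begin{enumerate}
\item $D(S_\theta(w))\le M_k$ whenever $\theta\in I_k$ and $\norm{w-\bar x}_\infty\le2\rho$.
\item $\rho\sum_kM_k\le3d(\bar x)+180\rho$.
\end{enumerate}
We call this sequence the \emph{envelope} at $\bar x$.
\end{lemma}

\begin{proof}
Let $A_k=S_{(k+3)\rho}(\bar x)$ and $B_k=S_{(k-2)\rho}(\bar x)$. The sets $S_\theta(w)$ of the first item lie between $A_k$ and $B_k$. We apply Lemma~\ref{Lem:max} to the function $T\mapsto D(A_k\cup T)$ on $B_k\setminus A_k$. This gives a set $T_k$ with $A_k\subseteq T_k\subseteq B_k$, such that $M_k=3D(T_k)$ satisfies the first item.

Each element belongs to $B_k\setminus A_k$ for exactly five values of $k$. So at most $5n$ indices have $A_k\ne B_k$, and they cost $O(n)$ queries in total. The other indices form at most $5n+1$ runs. The set $A_k$ is constant on each run, because $A_{k+1}\subseteq A_k\subseteq B_{k+1}$, so one query per run suffices. On the two infinite runs, $A_k$ is $V$ or $\varnothing$, and $M_k=0$.

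For the second item, restrict $k$ to a residue class modulo $5$. Since $A_k\subseteq T_k\subseteq B_k=A_{k-5}$, the sets $A_k$ and $T_k$ form a chain, and they are prefixes of a single permutation. Its greedy vector for $D$ has $\ell_1$-norm at most $6$, so $\sum_k|D(T_k)-D(A_k)|\le6$ over this class. The same holds with $S_{k\rho+s}(\bar x)$ in place of $T_k$, for any $s\in[0,\rho)$. Adding up the five classes,
\[
\sum_{k\in\mathbb Z}D(T_k)\le\sum_{k\in\mathbb Z}D(S_{k\rho+s}(\bar x))+60 .
\]
Integrating over $s\in[0,\rho)$ gives $\rho\sum_kD(T_k)\le d(\bar x)+60\rho$.
\end{proof}

\subsection{The Minimization Algorithm}

Algorithm~\ref{Algo:real} implements a phase by Poisson thinning \cite{LS79}. It uses the constant
\[
\nu=\frac{24\beta}{h\sigma}=\frac{2304\,nR^3}{\rho^2}.
\]

\begin{algorithm}[ht]
\caption{Implemented phase.}\label{Algo:real}
\textbf{Input:} an anchor $(y,P)$ and a real $0<\rho\le1/30$.\\
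\textbf{Output:} an anchor $(y',P')$.
\begin{enumerate}
\item Compute $b=g^P$. Draw $x(0)$, $p(0)$ and $\tau$ as in Algorithm~\ref{Algo:ideal}.
\item For $t\in[0,8]$, follow the free motion. Whenever $t$ is a multiple of $\rho$, recompute the envelope $(M_k)$ at $\bar x=x(t)$. Run a Poisson clock of rate $\nu\rho\sum_kM_k$. When it rings at time $t$:
\begin{enumerate}
\item Draw $k$ with probability proportional to $M_k$, a uniform $\theta\in I_k$, and a fresh $Z$. Let $S=S_\theta(x(t)+\sigma Z)$.
\item If $\norm Z_\infty>R$, reject. Otherwise, accept with probability $D(S)/M_k$.
\item On acceptance, run $\pair(x(t),\theta,S)$. If it outputs $(i,j)$, apply $\kick(i,j)$.
\end{enumerate}
\item Compute the output from $x(\tau)$ as in Algorithm~\ref{Algo:ideal}.
\end{enumerate}
\end{algorithm}

\begin{proposition}\label{Prop:real}
The output of Algorithm~\ref{Algo:real} satisfies $\E\,\Phi(y',P')\le\frac23\Phi(y,P)+15\rho$. The expected number of queries is $O\big(\frac{nR^4}\rho(1+\frac\alpha\rho)\big)$, and the expected number of other operations is at most $O(n)$ times this bound.
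\end{proposition}

\begin{proof}
Consider a process in which pairs $(\theta,Z)$ arrive with intensity $\nu D(S_\theta(x(t)+\sigma Z))$, with respect to time, the Lebesgue measure on $\theta$ and the law of $Z$. Suppose that each arrival triggers step 2(c). By Lemmas~\ref{Lem:pair} and~\ref{Lem:lambda}, $\kick(i,j)$ is then applied at rate $\frac\nu2\sigma C_{ij}(x(t))=12\beta C_{ij}(x(t))/h$. This is exactly the process of Algorithm~\ref{Algo:ideal}.

In Algorithm~\ref{Algo:real}, the speeds are at most $1$, so $\norm{x(t)-\bar x}_\infty\le\rho$. If $\norm Z_\infty\le R$, then $\norm{x(t)+\sigma Z-\bar x}_\infty\le2\rho$, and $D(S)\le M_k$ by Lemma~\ref{Lem:envelope}. The accepted pairs $(\theta,Z)$ therefore have the intensity above, restricted to $\norm Z_\infty\le R$. In particular, this intensity does not depend on the envelope. We couple the two algorithms so that they agree until the first arrival with $\norm Z_\infty>R$.

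We have $d(x+\sigma Z)\le6\norm{x+\sigma Z}_\infty\le6\big(1+\rho+\sigma(\norm Z_\infty-R)_+\big)$. By \eqref{Eq:tail}, the arrivals with $\norm Z_\infty>R$ have rate
\[
\nu\,\E\big[d(x+\sigma Z)\,\mathbf 1_{\norm Z_\infty>R}\big]\le13\nu ne^{-R}.
\]
Since $R^3\le e^{R/2}=(n/\rho)^{10}$, the coupling fails with probability at most $104\nu ne^{-R}\le2.4\cdot10^5\rho^8\le\rho/7$. As $0\le\Phi\le7$, the first claim follows from Theorem~\ref{Thm:phase}.

We have $d\le6$ on $[0,1]^n$. The coupling and Proposition~\ref{Prop:energy} thus give $\E\,d(x(t))\le8(\alpha+5\rho)+\rho$ in Algorithm~\ref{Algo:real}, for every $t$. By Lemma~\ref{Lem:envelope}, the clock rings $O(\nu(\alpha+\rho))$ times in expectation. A ring costs $O(\log n)=O(R)$ queries and $O(n\log n)$ operations, including the free motion since the previous event. The vector $b$ and the $O(1/\rho)$ envelopes cost $O(n/\rho)$ queries and $O(n^2/\rho)$ operations.
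\end{proof}

\begin{theorem}\label{Thm:main}
There is a classical algorithm that, given a submodular function $F:2^V\to[-1,1]$ and $0<\eps\le1$, outputs a set $\bar S$ with $\E[F(\bar S)]\le\min_SF(S)+\eps$. In expectation, it makes $O(\frac n\eps\log^4\frac n\eps)$ queries and runs in time $O(\frac n\eps\log^4\frac n\eps\cdot(\eo+n))$.
\end{theorem}

\begin{proof}
Let $\Delta_k=7(3/4)^k$ and $\rho_k=\Delta_k/210\le1/30$. Let $N$ be the least integer with $\Delta_N\le\eps$. Start from the anchor made of $y=0$ and any permutation. For $k=0,\dots,N-1$, apply Algorithm~\ref{Algo:real} to the current anchor with accuracy $\rho_k$.

Let $\Phi_k$ and $\alpha_k$ be the error and the gap after $k$ phases. We have $\Phi_0\le\Delta_0$. If $\E\Phi_k\le\Delta_k$, then Proposition~\ref{Prop:real} gives
\[
\E\Phi_{k+1}\le\Big(\frac23+\frac1{14}\Big)\Delta_k\le\Delta_{k+1}.
\]
Hence $\E\alpha_N\le\eps$. We round the last point to a set $\bar S$ using Proposition~\ref{Prop:lv}.

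For the cost, note that $\E\alpha_k\le\Delta_k/2=105\rho_k$, and that $\rho_k\ge\eps/210$ for $k<N$. Phase $k$ therefore makes $O(\frac n{\rho_k}\log^4\frac n\eps)$ queries in expectation. The geometric sum $\sum_{k<N}1/\rho_k$ is $O(1/\eps)$, which gives the query bound. The time bound follows in the same way.
\end{proof}

\begin{corollary}
For any $0<\eta\le1/2$, a set $\bar S$ with $F(\bar S)\le\min_SF(S)+\eps$ can be found with probability at least $1-\eta$, using $O(\frac n\eps\log^4\frac n\eps\cdot\log\frac1\eta)$ queries in the worst case.
\end{corollary}

\begin{proof}
Run the algorithm of Theorem~\ref{Thm:main} with accuracy $\eps/4$. Stop it and return $\varnothing$ if it exceeds four times the bound on its expected number of queries. By Markov's inequality, applied to the error and to the cost, a run succeeds with probability at least $1/2$. Output the best set among $\lceil\log_2(1/\eta)\rceil$ independent runs.
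\end{proof}

\end{document}
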